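# Twisted holomorphic forms and two problems of Campana on special manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We apply Demailly's integration by parts for twisted holomorphic p‑forms to solutions of collapsing Monge–Ampère equations. This describes the line bundles L ⊂ Ω^p of numerical dimension p, and we give two applications. First, we disprove Campana's conjecture that specialness is a deformation invariant: special, and even numerically special, projective threefolds can specialize smoothly to a non‑special one. We also show that specialness is always Zariski open in smooth projective families. Second, we show that Campana's question "is special equivalent to numerically special?" has a positive answer for projective manifolds whenever good minimal models exist, and hence unconditionally in dimension three.

## 1. Introduction

We work over ℂ. A *Bogomolov sheaf* on a compact Kähler manifold X is a line bundle L with a nonzero map θ: L → Ω_X^p, p ≥ 1, such that κ(L) ≥ p. The manifold X is *special* if it has no Bogomolov sheaf [Ca04]. Replacing κ by the numerical dimension ν gives *numerical Bogomolov sheaves* and *numerically special* manifolds [Wu]. Since κ ≤ ν, numerically special manifolds are special.

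Campana posed the following two problems.

**Conjecture I** ([Ca04, §6 of the arXiv version], [Ca11]). Specialness is invariant under smooth deformation.

**Question II** ([Ca20, Remark 7.3]). Is every special manifold numerically special?

### What was known

Conjecture I holds for curves and surfaces [Ca04]. In general it is still quoted as a conjecture in [Ok, §10].

For any L ⊂ Ω_X^p one has ν(L) ≤ p, by Mourougane [Mo] and Boucksom [Bo2]. Question II concerns the case of equality. Pereira, Rousseau and Touzet [PRT, Theorems A and E] answered it positively in two cases:

- p = 1;
- θ defines a nonsingular foliation of codimension p, and c₁(L) contains a smooth semipositive form of constant rank p.

Claudon and Touzet [CT] studied the second situation further, and left general numerical Bogomolov sheaves open. One cannot hope to prove κ(L) = p, since this fails on irreducible quotients of the bidisc.

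### Results

Write T_ac for the absolutely continuous part of a positive (1,1)‑current T, and put ker θ = {ξ : i_ξθ = 0}.

**Theorem A.** *Let θ: L → Ω_X^p be a numerical Bogomolov sheaf on a compact Kähler manifold. Then θ is decomposable at the general point, and F = ker θ is a foliation of codimension exactly p. Moreover c₁(L) contains a closed positive current T with ker T_ac = F almost everywhere.*

The next theorem settles Conjecture I for projective families.

**Theorem B.**

1. *For every n ≥ 3 there is a smooth projective family of n‑folds (X_t) over a smooth connected pointed curve (B,o) such that X_o is not special, while X_t is numerically special, hence special, for all t ≠ o.*
2. *In every smooth projective family over a complex variety, the set of special fibres is Zariski open.*

For Question II we use log abundance in the following form.

> **(GM_d)** Let Y be a projective manifold of dimension at most d. Let Δ be a ℚ‑divisor with simple normal crossing support and coefficients in [0,1). If K_Y+Δ is pseudo‑effective, then (Y,Δ) has a good minimal model.

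This is a theorem for d ≤ 3 [Ko, KMM]. A proof of log abundance in all dimensions was announced in September 2026 [OAI]. I have not verified that preprint, so I keep (GM) as an explicit hypothesis. It is used only in the following theorem.

**Theorem C.** *Let X be a projective n‑fold, and assume (GM_n), which holds if n ≤ 3. For every numerical Bogomolov sheaf θ: L → Ω_X^p there is a fibration of general type X ⇢ Y, with dim Y ≥ p, whose fibres are tangent to ker θ. In particular, X is special if and only if it is numerically special.*

### Method

Demailly [De] proved that ker θ is integrable whenever L is pseudo‑effective. He integrates by parts against a singular weight φ of L. The weight enters as e^φ, which is bounded, so its singularities do no harm.

The same computation for curvature ≥ −εω shows that the curvature is O(ε) along the leaves. The Monge–Ampère equation then forces it to stay positive across the leaves as ε → 0. The idea of combining a Bochner formula with the Calabi–Yau theorem comes from [Mo, Bo2], where it gives ν ≤ p. The new point is that in the case of equality the limit current keeps rank p. This current can then be restricted to fibres and pushed down to bases, which is how we use it in Theorems B(1) and C. The proof of Theorem B(2) is algebraic and independent of the rest.

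## 2. Background

### Currents

Let (X,ω) be compact Kähler of dimension n, and put dd^c = (i/2π)∂∂̄. A *weight* φ on L is a metric with |e|² = e^{−φ} in a local frame e, so that dd^cφ ∈ c₁(L).

The volume vol(α) of a pseudo‑effective class α is the supremum of ∫S_ac^n over the closed positive currents S ∈ α. We use Boucksom's theorem [Bo1, Theorem 1.2 and §4.2]:

**(V)** There is a closed positive current S ∈ α with S_ac^n = (vol(α)/∫ω^n) ω^n almost everywhere.

By definition, ν(L) ≥ k if there is c > 0 such that, for every ε > 0, some closed positive current S ∈ c₁(L)+ε[ω] satisfies ∫S_ac^k ∧ ω^{n−k} ≥ c. One usually asks S to have analytic singularities. This makes no difference, by regularization [Bo1, §2.1] and Fatou's lemma. Adding εω to a current gives the following two facts.

**(N1)** If ν(L) ≥ k, then vol(c₁(L)+ε[ω]) ≥ c′ε^{n−k} for some c′ > 0 and all ε > 0.

**(N2)** If T ∈ c₁(L) is closed and positive, and T_ac has rank ≥ k on a set of positive measure, then ν(L) ≥ k.

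We also need to slice currents.

**(S)** Let f be a holomorphic submersion and φ a plurisubharmonic (psh) function on its source. On almost every fibre X_y, one has (dd^c(φ|X_y))_ac = (dd^cφ)_ac|X_y almost everywhere.

Indeed, by Fubini's theorem the vertical coefficients of dd^cφ disintegrate into the coefficients of dd^c(φ|X_y). A null set carrying their singular part meets almost every fibre in a null set.

### Fibrations

A *fibration* is a dominant map with connected general fibre. Let f: X → Y be a holomorphic fibration of projective manifolds. For a prime divisor D ⊂ Y, let m_D be the smallest multiplicity of a component of f\*D dominating D. Put

Δ_f = Σ (1 − 1/m_D) D.

The following facts are from [Ca04, §§1–2]. Every rational fibration of X has a *neat model* f: X′ → Y with these properties:

- X′ and Y are smooth, and X′ → X is a birational morphism;
- every divisor of X′ whose image in Y has codimension ≥ 2 is contracted in X;
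- Δ_f has simple normal crossing support.

The fibration is *of general type* if dim Y > 0 and K_Y+Δ_f is big on such a model. A projective manifold is special if and only if it has no fibration of general type.

### Foliations

We use two results.

**(D)** [De] If L is pseudo‑effective on a compact Kähler manifold and θ: L → Ω^p is nonzero, then ker θ is integrable.

**(CP)** [CP, BDPP] Let G be a nonzero foliation on a projective manifold. If K_G = det G^∨ is not pseudo‑effective, there is a rational fibration with positive‑dimensional fibres tangent to G.

## 3. Proof of Theorem A

In a local frame of L, we regard θ as a holomorphic p‑form. For a weight φ on L, the form

μ_φ = e^φ i^{p²} θ ∧ θ̄

is globally defined. It has bounded coefficients when φ is quasi‑psh, that is, locally psh plus smooth.

The following lemma is Demailly's integration by parts, without a sign assumption on the curvature.

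**Lemma 1.** *If p < n and φ is a quasi‑psh weight on L, then*

∫_X (dd^cφ)_ac ∧ μ_φ ∧ ω^{n−p−1} ≤ 0.

*Proof.* First let φ be smooth, and put ∂_φθ = ∂θ + ∂φ∧θ. Since θ is holomorphic,

i∂∂̄μ_φ = i∂∂̄φ ∧ μ_φ + e^φ i^{(p+1)²} ∂_φθ ∧ conj(∂_φθ).

The last term is nonnegative after multiplication by ω^{n−p−1}. Hence

(1) dd^cμ_φ ∧ ω^{n−p−1} ≥ γ ∧ μ_φ ∧ ω^{n−p−1}, where γ = (dd^cφ)_ac.

For general φ, work in a chart and take convolutions φ_δ = φ∗ρ_δ. The singular part of dd^cφ is positive, so dd^cφ_δ ≥ γ∗ρ_δ. Also γ∗ρ_δ → γ in L¹_loc. The functions e^{φ_δ} are locally uniformly bounded and converge to e^φ almost everywhere.

Since μ_{φ_δ} ∧ ω^{n−p−1} is a positive form, we can pass to the limit. Thus (1) holds for φ in the sense of distributions, on each chart and therefore on X. The left side of (1) has integral zero, because ω is closed. ∎

*Proof of Theorem A.*

**Step 1: approximate solutions.** Fix a smooth weight φ₀ and a sequence ε_j → 0. By (N1) and (V), there are positive currents

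S_j = dd^c(φ₀+u_j) + ε_jω, with sup u_j = 0,

whose absolutely continuous parts M_j satisfy

(2) det M_j ≥ c ε_j^{n−p} almost everywhere.

Determinants and traces are taken with respect to ω. After passing to a subsequence, u_j → u in L¹. Then S_j converges weakly to the positive current T = dd^c(φ₀+u) ∈ c₁(L).

If p < n, Lemma 1 and the bound e^{u_j} ≤ 1 give

(3) ∫_X e^{u_j} M_j ∧ μ_{φ₀} ∧ ω^{n−p−1} ≤ ε_j ∫_X μ_{φ₀} ∧ ω^{n−p}.

**Step 2: linear algebra.** Let N_x = {η ∈ Ω¹_{X,x} : η∧θ_x = 0}. On a dense Zariski open set X°, θ does not vanish and N is a vector bundle, of rank k say. The product of a basis of N_x divides θ_x. So k ≤ p, with equality exactly when θ_x is decomposable.

Let V ⊂ T_{X°} be the annihilator of N, and let W be its orthogonal complement. Their ranks are n−k and k.

Fix a ball U ⋐ X°. The Hermitian forms η ↦ ‖η∧θ‖² and η ↦ ‖η|_V‖² have the same kernel N, so they are uniformly comparable on U. Every semipositive (1,1)‑form M is pointwise a sum of forms iη∧η̄. For p < n we therefore get

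(4) M ∧ μ_{φ₀} ∧ ω^{n−p−1} ≥ c_U tr(M|_V) ω^n on U.

If p = n, then V = 0, and (3) and (4) are not needed.

**Step 3: θ is decomposable.** The three sequences of nonnegative functions

−u_j, tr M_j, ε_j^{−1} e^{u_j} tr(M_j|_V)

are bounded in L¹(U). For the second, this holds because the mass of S_j is cohomological. For the third, it follows from (3) and (4).

Let δ > 0 be small. By Chebyshev's inequality, there are R ≥ 1 and sets U_j ⊂ U, with U∖U_j of measure at most δ, on which all three functions are at most R. By (2) and Fischer's determinant inequality, almost everywhere on U_j we have

(5) c ε_j^{n−p} ≤ det(M_j|_W) det(M_j|_V) ≤ det(M_j|_W) (R e^R ε_j)^{n−k}.

Since det(M_j|_W) ≤ R^k, letting j → ∞ gives k ≥ p. Thus k = p, θ is decomposable on X°, and V = ker θ there. By (D), F = ker θ is a foliation, and it has codimension p.

**Step 4: the limit keeps its rank.** Let λ_j be the smallest eigenvalue of M_j|_W, and put h_j = min(1,λ_j). By (5) and the bound tr M_j ≤ R, there is a(δ) > 0, independent of j, such that h_j ≥ a(δ) almost everywhere on U_j.

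Let h be a weak‑∗ limit of a subsequence of (h_j) in L^∞(U). If E ⊂ U has measure greater than 2δ, then ∫_E h_j ≥ δ·a(δ) for all j, so ∫_E h > 0. As δ is arbitrary, h > 0 almost everywhere.

For every smooth section w of W, we have S_j(w,w̄) ≥ h_j|w|² as measures. In the limit, T(w,w̄) ≥ h|w|². Take absolutely continuous parts, and let w run through the ℚ(i)‑linear combinations of a frame. This shows that T_ac is positive definite on W almost everywhere in U.

Finally, apply Lemma 1 to the psh weight φ₀+u. Together with (4), it gives T_ac|_V = 0 almost everywhere in U. Since T_ac is semipositive, its kernel is exactly V. The ball U was arbitrary and T does not depend on it, so the theorem follows. ∎

## 4. Restriction and descent

In this section f: X → Y is a holomorphic fibration of projective manifolds. In Lemmas 2 and 3, θ: L → Ω_X^p is a numerical Bogomolov sheaf, with F and T = dd^cφ as in Theorem A.

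**Lemma 2.** *If the general fibre of f is numerically special, then it is tangent to F.*

*Proof.* Let q be the codimension of F ∩ T_{X/Y} in T_{X/Y} at a general point. Suppose q > 0.

On a general fibre X_y, the bundle Ω_X^p|X_y has a filtration with quotients Λ^a(T_yY)^∨ ⊗ Ω_{X_y}^{p−a}. At a general point, θ is a product of p covectors. We can choose them so that p−q are conormal to X_y and the other q are independent on X_y. So θ lies in step a = p−q of the filtration and has nonzero image in the corresponding quotient. A suitable component of this image is a nonzero map L|X_y → Ω_{X_y}^q.

By Theorem A and (S), for almost every y the absolutely continuous part of T|X_y has rank q almost everywhere. By (N2), L|X_y is a numerical Bogomolov sheaf. This is a contradiction. ∎

**Lemma 3.** *Suppose the general fibre of f is tangent to F. Then F is the pull‑back of a foliation G of codimension p on Y. If M is the determinant of the conormal sheaf of G, then c₁(M+Δ_f) contains a closed positive current T′ with ker T′_ac = G almost everywhere.*

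*Proof.* The sheaf F is stable under brackets with vertical vector fields. So the subspace df(F) ⊂ T_yY is constant along a general fibre, and this defines G.

Let ϑ: M → Ω_Y^p be the form defining G. It vanishes only in codimension ≥ 2. Let Y° be a dense Zariski open set over which f is smooth and ϑ has no zero.

Over Y° we can write θ = s·f\*ϑ in local frames, with s holomorphic. The psh function φ + log|s|² depends only on the frame of M. It is constant on the fibres, which are compact and connected. Hence it equals f\*ψ for a psh weight ψ on M|Y°, and

(6) f\*(e^ψ i^{p²} ϑ∧ϑ̄) = μ_φ, f\*(dd^cψ)_ac = T_ac.

Let D ⊂ Y∖Y° be a prime divisor. Choose a component D′ of f\*D that dominates D and has multiplicity m = m_D. Near a general point of D′ there are coordinates in which

f(z) = (z₁^m, z₂, …, z_d) = (w₁, …, w_d),

and ϑ does not vanish near the image point. Therefore |f\*ϑ| ≥ c|z₁|^{m−1}. Since μ_φ is bounded, (6) gives

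e^ψ |w₁|^{2(1−1/m)} ≤ C.

Let s_D be the canonical section of 𝒪(D). The psh weight ψ + Σ(1−1/m_D) log|s_D|² on (M+Δ_f)|Y° is thus bounded above near the general point of every boundary divisor. It extends as a psh weight across these points, and then across the remaining set of codimension ≥ 2. By (6), its curvature T′ has the required kernel. ∎

**Corollary 4.** *Suppose that Y is a curve of genus ≤ 1, that every fibre of f has a reduced component, and that the general fibre is numerically special. Then X is numerically special.*

*Proof.* Suppose X has a numerical Bogomolov sheaf. By Lemma 2 the general fibre is tangent to F, so p = 1, G = 0 and M = K_Y. Since Δ_f = 0, Lemma 3 gives a nonzero positive current in c₁(K_Y). This contradicts deg K_Y ≤ 0. ∎

## 5. Proof of Theorem B(1)

We construct fibrations X_t → ℙ¹ with five nowhere reduced fibres for t = o, and with none for t ≠ o.

Nowhere reduced fibres with coprime multiplicities were exploited in [Ca05, BCJW], and elliptic threefolds over elliptic surfaces in [BT]. Here we use a deformation of a Kodaira fibre II\*, which has one reduced component, to a fibre III\*, which has two. We contract one reduced component throughout the family.

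### Step 1: a family of rational elliptic surfaces

Let C = {s₁ = 0} be a smooth Weierstrass cubic in coordinates [x:y:z], with origin o and flex tangent ℓ = {z = 0}. Let B ⊂ C be an affine neighbourhood of o on which τ = z/x is regular and which contains no point of order 2. For t ∈ B, the line ℓ_t = {z = τ(t)x} cuts C in the three points t, −t, o.

The cubic form s₂ = z²(z − τx) therefore cuts out on C×B the sum of the nine sections

p₁ = t, p₂ = −t, p₃ = … = p₉ = o.

Blow up ℙ²×B along p₁, …, p₉ in this order. Each centre is taken on the strict transform of C×B, which remains isomorphic to C×B. We obtain a smooth projective family ℛ → B of surfaces R_t.

At each step, divide s₁ and s₂ once by the equation of the exceptional divisor. After nine steps they have no common zero. They define ρ = s₁/s₂: ℛ → ℙ¹. Each ρ_t is a genus one fibration with fibre class −K_{R_t}.

Let e_i ⊂ R_t be the strict transform of the i‑th exceptional curve. Then e₉ is a section of ρ_t.

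Along the j‑th exceptional curve lying over the point o, the curves C and ℓ vanish to orders j and min(j,3). For t ≠ o, the line ℓ_t vanishes there to order 1. This gives

ρ_o\*(∞) = 3ℓ + 2e₁ + 4e₂ + 6e₃ + 5e₄ + 4e₅ + 3e₆ + 2e₇ + e₈,

ρ_t\*(∞) = ℓ_t + 2ℓ + 2e₃ + 3e₄ + 4e₅ + 3e₆ + 2e₇ + e₈ for t ≠ o.

Since p₈ = p₉, the curves e₈ form a ℙ¹‑bundle 𝒜 ⊂ ℛ over B. In every fibre, e₈² = −2 and e₈·e₉ = 1.

### Step 2: contraction and base change

Choose a relatively ample divisor H with H·e₈ = 2k. Then H+k𝒜 is relatively nef and big, and among curves in the fibres it is trivial only on the e₈. As −K_ℛ is relatively nef, the base point free theorem gives a projective contraction c: ℛ → ℛ′ of exactly these curves.

We have R¹c_∗𝒪 = 0, so each fibre R′_t is the contraction of e₈ to a node. A deformation of a node is locally of the form uv = w² + a(t). Here a ≡ 0, since the node persists. So along its singular curve, ℛ′ is locally isomorphic over B to (ℂ²/±1) × (disc).

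Since e₈·e₉ is odd, the image of the divisor swept out by e₉ is not Cartier at the nodes. Its divisorial sheaf is therefore locally the sheaf of odd functions.

The map ρ descends to ℛ′. Choose β: ℙ¹ → ℙ¹ of degree 5, branched only over regular values of ρ_o. After shrinking B, these are regular values of every ρ_t. Define:

- 𝒮, the base change of ℛ′ by β, with its genus one fibrations g_t: S_t → ℙ¹;
- Σ ⊂ 𝒮, the divisor induced by e₉;
- b₁, …, b₅, the points of β^{−1}(∞).

Each S_t is smooth except for five nodes. Moreover:

**(a)** Every component of g_o\*(b_i) has multiplicity ≥ 2.

**(b)** For t ≠ o, every fibre of g_t contains a smooth point of S_t at which g_t is a submersion.

Statement (a) holds because e₈ has been contracted. For (b), take a general point of ℓ_t in the fibres over the b_i, and the point of the section in the other fibres.

### Step 3: smooth threefolds over the nodal surfaces

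Put ℰ = 𝒪 ⊕ 𝒪(Σ) and

P = Proj_𝒮 ⊕_{k≥0} (Sym^{2k}ℰ ⊗ Sym^{2k}ℰ)^{∨∨}.

Over the smooth locus of 𝒮, this is a ℙ¹×ℙ¹‑bundle. Near a node it is the product of a disc in B with the quotient of ℂ²×ℙ¹×ℙ¹ by the involution

(v, [x₀:x₁], [y₀:y₁]) ↦ (−v, [x₀:−x₁], [y₀:−y₁]).

Thus P → B is smooth except at twenty points in each fibre. The invariant forms x_i²y_j² have no common zero. So 𝒪(2,2) descends to a line bundle on P that is generated by its sections locally over 𝒮.

Choose a line bundle Q on 𝒮 such that (Sym²ℰ ⊗ Sym²ℰ)^{∨∨} ⊗ Q is generated by a finite‑dimensional space Λ of global sections. Then Λ is a base point free linear system on P. Let 𝒳 ⊂ P be a general member, with projections h_t: X_t → S_t.

By Bertini's theorem, X_o is smooth and misses the twenty singular points of P_o. It also contains none of the five fibres of P_o over the nodes. After shrinking B, the family 𝒳 → B is smooth and projective.

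A form of bidegree (2,2) whose zero scheme has no reduced curve component is the square of a form of bidegree (1,1), possibly zero. Such squares have codimension 5 in the 9‑dimensional space of all (2,2)‑forms. Since dim 𝒮 = 3, a general member of Λ takes no such value on the smooth locus of 𝒮. Hence:

**(c)** Over every smooth point of S_t, the fibre of h_t is a connected curve of arithmetic genus one with a reduced component. At a general point of that component, h_t is a submersion.

In particular X_t is connected, and f_t = g_t∘h_t: X_t → ℙ¹ is a fibration.

### Step 4: X_o is not special

All fibres of h_o are curves. So every component D_j of the divisor Σ_i f_o\*(b_i) = Σ_j m_jD_j dominates a component of some g_o\*(b_i). By (a), m_j ≥ 2.

The differential of f_o gives an inclusion

L = f_o\*K_{ℙ¹} + Σ(m_j−1)D_j ⊂ Ω¹_{X_o}.

Since 2(m_j−1) ≥ m_j, we have

2L ≥ f_o\*(2K_{ℙ¹} + b₁ + … + b₅) = f_o\*𝒪(1).

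Thus κ(L) ≥ 1, and L is a Bogomolov sheaf.

### Step 5: X_t is numerically special for t ≠ o

A smooth curve of genus one is numerically special, since its canonical bundle has degree zero.

A general fibre of f_t is a smooth surface fibred in genus one curves over a genus one curve. By (c), every fibre of that fibration has a reduced component. So the surface is numerically special, by Corollary 4.

By (b) and (c), every fibre of f_t contains a point where f_t is a submersion, and hence has a reduced component. A second application of Corollary 4 shows that X_t is numerically special.

For n > 3, use the family X_t × (ℙ¹)^{n−3}. The Bogomolov sheaf of Step 4 pulls back to the central fibre. Corollary 4, applied repeatedly, handles the other fibres. ∎

## 6. Proof of Theorem B(2)

We use the theorem of Hacon, McKernan and Xu [HMX, Theorem 1.3]. It gives an integer m = m(p) with the following property. If (Y,Δ) is a projective log canonical pair of dimension p, with coefficients in {1−1/k : k ≥ 1} and with K_Y+Δ big, then |⌊m(K_Y+Δ)⌋| defines a birational map.

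**Claim.** A projective manifold X is not special if and only if, for some p ≥ 1, it carries a line bundle L with

(7) Hom(L,Ω_X^p) ≠ 0 and h⁰(k·m(p)·L) ≥ (k+p)!/(k! p!) for all k ≥ 1.

Condition (7) clearly gives a Bogomolov sheaf.

Conversely, let f: X′ → Y be a neat model of a fibration of general type. Put p = dim Y and m = m(p). Let L ⊂ Ω_X^p be the saturated line bundle that agrees generically with f\*K_Y.

Pull back a section of ⌊m(K_Y+Δ_f)⌋ to a rational section of mL. Consider a divisor that dominates D ⊂ Y with multiplicity m′ ≥ m_D. Along it, the order of the pulled‑back section is at least

m(m′−1) − m·m′(1−1/m_D) ≥ 0.

Divisors with smaller image are contracted in X, so the section is holomorphic on X. Hence mL has p+1 algebraically independent sections. Their monomials give (7), which proves the claim.

Now let 𝒳 → B be a smooth projective family of connected n‑folds. The assertion is étale‑local on B, so we may assume that B is affine and that the family has a section.

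Fix p and a relatively ample line bundle A. Embed Ω^p_{𝒳/B} as a subbundle of a direct sum of copies of a power of A. This bounds L·A^{n−1} from above, uniformly for all pairs (t,L) satisfying (7).

The bundles mL are then represented by effective divisors of bounded degree, so they form a bounded family. By Riemann–Roch, the bundles L have only finitely many Hilbert polynomials. They therefore lie in an open and closed subscheme Π ⊂ Pic_{𝒳/B} of finite type. Since the family is smooth, Π is proper over B [BLR, §§8.2 and 8.4].

By semicontinuity applied to the Poincaré bundle, each condition in (7) is closed in Π. Their intersection is closed, and so is its image in B. By the claim, the union of these images for 1 ≤ p ≤ n is the non‑special locus. ∎

## 7. Proof of Theorem C

Among the rational fibrations f: X ⇢ Y with general fibre tangent to F = ker θ, choose one with dim Y minimal. The identity map is allowed. By Theorem A, dim Y ≥ p.

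The pull‑back of (L,θ) to a smooth modification of X is again a numerical Bogomolov sheaf, by Theorem A and (N2). So we may assume that f is a neat model. Put Δ = Δ_f, and let G, M and T′ be given by Lemma 3.

By minimality:

(∗) No rational fibration of Y with positive‑dimensional fibres is tangent to G.

By (CP), K_G is pseudo‑effective. If G = 0, we read K_G = 0. Now

K_Y + Δ = K_G + (M+Δ).

Adding a closed positive current in c₁(K_G) to T′, we get a closed positive current S ∈ c₁(K_Y+Δ) with

(8) ker S_ac ⊂ G almost everywhere.

In particular K_Y+Δ is pseudo‑effective. By (GM_n), the pair has a good minimal model (Y₁,Δ₁). Thus:

- Y₁ is normal and projective, and an open set Y₁° with complement of codimension ≥ 2 is identified with an open subset of Y;
- there is a holomorphic fibration g: Y₁ → Z with K_{Y₁}+Δ₁ ∼_ℚ g\*H and H ample;
- κ(K_Y+Δ) = dim Z.

The current S is the curvature of a psh weight on g\*H over Y₁°. Since Y₁ is normal, this weight extends to a psh weight on Y₁, by the Grauert–Remmert extension theorem. In a local frame of a multiple of H, the weight is constant on each fibre of g, because the fibres are compact and connected.

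So the tangent spaces of the general fibres of g lie in ker S_ac almost everywhere. By (8), these fibres are tangent to G. By (∗), they are points.

Hence dim Z = dim Y and K_Y+Δ is big. Thus f is of general type, and X is not special. The converse implication in the theorem follows from κ ≤ ν. ∎

**Remark.** If F has algebraic leaves, then G = 0 and (8) gives vol(K_Y+Δ) > 0 directly. In that case (GM) is not needed in any dimension.
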